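\documentclass[a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\co}{\mathcal{O}}
\newcommand{\cx}{\mathcal{X}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\ch}{\mathcal{H}}
\newcommand{\hk}{\mathrm{HK}}
\newcommand{\dr}{\mathrm{dR}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\dlog}{\operatorname{dlog}}

\begin{document}

\title{Outer weights, formality of the skeleton and Hodge symmetry for rigid spaces with projective semistable reduction}
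\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $X$ be a smooth proper $p$-adic rigid space with projective strictly semistable reduction.
In every dimension and every degree we prove the monodromy-weight conjecture for the highest and lowest weights, with no hypothesis on the strata of the special fibre.
We show that the Berkovich space of $X$ is formal, and we deduce new cases of Hodge symmetry.
The proofs rest on a Bochner identity on the dual complex and on overconvergent Hyodo--Kato theory.

\medskip\noindent
\textit{Key Words}: Monodromy-weight conjecture, Hyodo--Kato cohomology, dual complex, formality.\\
\textit{Mathematics Subject Classification}: 14G22, 14F30, 55P62
\end{abstract}

\tableofcontents

\addcontentsline{toc}{section}{Introduction}
\section*{Introduction}

In this article we show that each cohomology class on the dual complex of a projective semistable log variety has a canonical representative, and that these representatives form an algebra.
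We apply this to rigid spaces which need not be algebraic.

Let $X$ be a smooth proper rigid space over a $p$-adic field $K$.
The existence of a formal model with projective special fibre has been proposed as a substitute for the K\"ahler condition \cite{HansenLi}.
Three questions test this proposal.
The first is whether the cohomology of such an $X$ satisfies the monodromy-weight conjecture and the hard Lefschetz theorem.
For semistable models this goes back to Kato and Mokrane; see \cite[\S3]{Nakkajima2026}, \cite{Achinger} and \cite[Conj.~1.4.7]{HansenZavyalov}.
The second, asked by Petrov and Zavyalov \cite{PetrovZavyalov}, is whether the cohomology algebra is formal.
The third, asked by Hansen and Li, is whether the numbers $h^{i,j}=\dim H^j(X,\Omega^i)$ are symmetric.

The usual approach to the first question goes through the weight spectral sequence \cite{RapoportZink,Mokrane}.
It needs the standard conjectures for the strata of the special fibre \cite{MSaito}, and has been carried out in low dimensions and for special strata, for instance by Ito \cite{Ito}.
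Achinger \cite{Achinger} proved hard Lefschetz for $H^1$ and for special fibres of combinatorial type.
Petrov and Zavyalov derived formality from the monodromy-weight conjecture.
Hodge symmetry holds in degree one \cite{HansenLi}, and for good ordinary or combinatorial reduction \cite{Achinger}.
For good reduction, Petrov \cite{Petrov} showed that it holds in degree two and can fail in degrees at least three.

Suppose now that $X$ has a strictly semistable formal model with projective special fibre.
Write $|X_C|$ for the topological space underlying the Berkovich space of $X$ over $C=\mathbb{C}_p$.
We prove the following statements in all dimensions and degrees.
\begin{enumerate}
\item The map $N^n\colon \gr^W_{2n}H^n\to\gr^W_0H^n$ is bijective, in $\ell$-adic and in Hyodo--Kato cohomology.
In $\ell$-adic cohomology, hard Lefschetz holds on these two pieces (Theorem~\ref{thm: outer}).
\item The space $|X_C|$ is formal over $\Q$ (Theorem~\ref{thm: formal}).
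If its cohomology satisfies Poincar\'e duality in dimension $m$, then $b_n(|X_C|)\leqslant\binom{m}{n}$.
This bound also holds for all smooth proper varieties over $K$ (Corollary~\ref{cor: torus bound}).
\item Both $h^{n,0}$ and $h^{0,n}$ are at least $b_n(|X_C|)$.
Both equal this number if all strata are rational varieties.
Moreover $h^{2,0}=h^{0,2}$ as soon as the double loci are rational, whatever the components are (Theorem~\ref{thm: hodge}, where the hypotheses are weaker).
\end{enumerate}
Thus, for semistable models, we settle the first question in the outer weights, and the second for the Berkovich space, whose cohomology is the weight zero part.
To our knowledge these statements are new in this generality.
We do not settle the three questions in full.
The intermediate weights, Hodge symmetry in degree two for arbitrary double loci, and models which are not semistable are beyond our method.

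The proof of (i) follows the pattern of Siu's theorem that harmonic maps from K\"ahler manifolds to suitably curved targets are pluriharmonic \cite{Siu}.
The Laplacian we use is the one on the edge of the weight spectral sequence, as in \cite{GuillenNavarro,MSaito}.
On this edge only divisors occur, so the Hodge index theorem suffices.
For (ii) we show in addition that the resulting pluriharmonicity condition is given by a derivation.
For (iii) we use weak admissibility as in \cite{Petrov}, and we restrict Hyodo--Kato classes to overconvergent tori.

\subsection*{Overview of the paper}

Section~\ref{sec: pluriharmonic} concerns the special fibre alone and works over any algebraically closed field.
We define pluriharmonic forms in \S\ref{subsec: prelim}, show in \S\ref{subsec: bochner} that they compute the cohomology of the dual complex, and multiply them in \S\ref{subsec: product}.

Section~\ref{sec: homotopy} draws the consequences for homotopy types.

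In Section~\ref{sec: weights} we recall the weight spectral sequence, prove the theorem on outer weights, and deduce a symmetry of Frobenius slopes.

Section~\ref{sec: hodge} compares the Hodge numbers $h^{n,0}$ and $h^{0,n}$.

\subsection*{Notation and conventions}

Let $K$ be a finite extension of $\Q_p$, with ring of integers $\co_K$, uniformizer $\pi$ and residue field $k$.
Put $F=W(k)[1/p]$, let $F^{\mathrm{nr}}$ be its maximal unramified extension, and let $C$ be the completed algebraic closure of $K$.
The letter $\ell$ denotes a prime different from $p$.

A formal $\co_K$-scheme is \emph{strictly semistable} if it is Zariski locally \'etale over some $\operatorname{Spf}\co_K\langle t_0,\ldots,t_d\rangle/(t_0\cdots t_r-\pi)$.
We say that $X$ has \emph{projective strictly semistable reduction} if it is the generic fibre of a proper strictly semistable formal scheme $\cx$ whose special fibre $Y$ is projective.
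We assume $X$ to be geometrically connected of dimension $d$.
Our statements are unaffected by unramified extensions of $K$, so we also assume that the strata of $Y$ are geometrically connected.
An ample line bundle on $Y$ is not assumed to lift to $\cx$.

For a smooth projective variety $Z$, we write $N^1(Z)$ for the space of $\Q$-divisors modulo numerical equivalence.
Contraction of a form with a vector $v$ is denoted by $\iota(v)$.
We omit Tate twists when Frobenius plays no role.

\section{Pluriharmonic forms on the dual complex}\label{sec: pluriharmonic}

In this section we construct a graded algebra of piecewise constant differential forms which maps isomorphically onto the cohomology of the dual complex.

\subsection{Preliminaries}\label{subsec: prelim}

Let $Y=\bigcup_{i\in I}Y_i$ be a connected projective simple normal crossing variety of pure dimension $d$ over an algebraically closed field.
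Its \emph{strata} are the connected components of the intersections of the $Y_i$.
The dual complex $\Delta$ has one $n$-simplex $\sigma$ for each stratum $Y_\sigma$ of dimension $d-n$.
The vertex set of $\sigma$ is $V(\sigma)=\{i\mid Y_\sigma\subset Y_i\}$.
Let $\Delta_n$ be the set of $n$-simplices.
We write $\sigma\succ\rho$ if $\rho$ is a facet of $\sigma$, that is, if $Y_\sigma$ is a divisor on $Y_\rho$.

We assume that we are given line bundles $\cl_i$ on $Y$ with
\begin{equation}\label{eq: bundles}
\bigotimes_{i\in I}\cl_i\cong\co_Y,\qquad
\cl_i|_{Y_\sigma}\cong\co_{Y_\sigma}(Y_i\cap Y_\sigma)\quad\text{for }i\notin V(\sigma).
\end{equation}
On the special fibre of a strictly semistable formal scheme, take $\cl_i=\co(Y_i)|_Y$.
From \eqref{eq: bundles} we obtain the triple point formula
\begin{equation}\label{eq: triple}
\sum_{i\in V(\sigma)}[\cl_i]+\sum_{\tau\succ\sigma}[Y_\tau]=0\qquad\text{in }N^1(Y_\sigma).
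\end{equation}

An ordering of $I$ orients the simplices and defines incidence signs $[\sigma:\rho]$.
Let $C^\bullet$ be the rational cochain complex of $\Delta$, with $(\delta c)(\tau)=\sum_{\sigma\prec\tau}[\tau:\sigma]c(\sigma)$.

\begin{definition}
For $c\in C^n$ and $\rho\in\Delta_{n-1}$, put
\[D_\rho(c):=\sum_{\sigma\succ\rho}[\sigma:\rho]\,c(\sigma)\,[Y_\sigma]\in N^1(Y_\rho).\]
We call $c$ \emph{pluriharmonic} if $\delta c=0$ and $D_\rho(c)=0$ for all $\rho\in\Delta_{n-1}$.
We denote the space of pluriharmonic $n$-cochains by $\ch^n$.
\end{definition}

This definition involves no polarization.
For $n=0$ the second condition is empty.

Next we interpret cocycles as differential forms.
Let $(e_i)$ be the standard basis of $\Q^{V(\sigma)}$, let $\varepsilon$ be the sum of the coordinates, and let $T_\sigma=\ker\varepsilon$ be the tangent space of $\sigma$.

\begin{definition}
A \emph{piecewise constant $n$-form} is a family $\alpha=(\alpha_\sigma\in\bigwedge^nT_\sigma^\vee)_\sigma$, indexed by all simplices, which is compatible with restriction to faces.
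Its associated cochain is given on $\sigma=(i_0<\cdots<i_n)$ by
\[c_\alpha(\sigma):=\alpha_\sigma(e_{i_1}-e_{i_0},\ldots,e_{i_n}-e_{i_0})=n!\int_\sigma\alpha.\]
\end{definition}

\begin{lemma}\label{lem: constant}
The map $\alpha\mapsto c_\alpha$ is a bijection from piecewise constant $n$-forms to $n$-cocycles.
\end{lemma}

\begin{proof}
Both sides consist of compatible families over the closed simplices, so it suffices to treat a single simplex with vertex set $V$ and tangent space $T$.
Its $n$-cochains form the space $\bigwedge^{n+1}(\Q^V)^\vee$, and $\delta$ is multiplication by $\varepsilon$.
The Koszul complex of $\varepsilon$ is exact.
Hence multiplication by $\varepsilon$ identifies
\[\textstyle\bigwedge^nT^\vee=\bigwedge^n(\Q^V)^\vee\big/\,\varepsilon\wedge\bigwedge^{n-1}(\Q^V)^\vee\]
with the $n$-cocycles.
This identification is $\alpha\mapsto c_\alpha$.
\end{proof}

From now on we also regard elements of $\ch^n$ as piecewise constant forms.

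\subsection{A Bochner identity}\label{subsec: bochner}

Fix an ample line bundle $L$ on $Y$, and let $w_\sigma>0$ be the degree of $Y_\sigma$ with respect to $L$.
We give $C^n$ the positive definite inner product
\begin{equation}\label{eq: inner}
\langle c,c'\rangle:=\sum_{\sigma\in\Delta_n}w_\sigma\,c(\sigma)\,c'(\sigma).
\end{equation}
For $1\leqslant n\leqslant d$, $c\in C^n$ and $b\in C^{n-1}$, the definitions give
\begin{equation}\label{eq: adjoint}
\langle c,\delta b\rangle=\sum_{\rho\in\Delta_{n-1}}b(\rho)\,\big(D_\rho(c)\cdot L^{d-n}\big)_{Y_\rho}.
\end{equation}

\begin{proposition}\label{prop: bochner}
For $1\leqslant n\leqslant d-1$ and $c\in C^n$ we have
\[\sum_{\rho\in\Delta_{n-1}}\big(D_\rho(c)^2\cdot L^{d-n-1}\big)_{Y_\rho}=-\langle\delta c,\delta c\rangle.\]
\end{proposition}

\begin{proof}
We expand the squares on the left, beginning with the diagonal terms.
Let $\sigma\in\Delta_n$, and let $\rho$ be its facet opposite to the vertex $i$.
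By \eqref{eq: bundles}, the normal bundle of $Y_\sigma$ in $Y_\rho$ is $\cl_i|_{Y_\sigma}$.
By \eqref{eq: triple}, the total coefficient of $c(\sigma)^2$ is therefore
\[\sum_{i\in V(\sigma)}\big(\cl_i\cdot L^{d-n-1}\big)_{Y_\sigma}=-\sum_{\tau\succ\sigma}w_\tau.\]

Now let $\sigma\neq\sigma'$ have a common facet $\rho$.
The divisors $Y_\sigma$ and $Y_{\sigma'}$ on $Y_\rho$ meet transversally in the disjoint union of the $Y_\tau$ with $\tau\succ\sigma$ and $\tau\succ\sigma'$.
Conversely, two distinct facets $\sigma,\sigma'$ of $\tau\in\Delta_{n+1}$ have a unique common facet $\rho$.
The identity $\delta^2=0$ gives
\[[\sigma:\rho]\,[\sigma':\rho]=-[\tau:\sigma]\,[\tau:\sigma'].\]
Altogether the left hand side equals
\[-\sum_{\tau\in\Delta_{n+1}}w_\tau\sum_{\sigma,\sigma'\prec\tau}[\tau:\sigma][\tau:\sigma']\,c(\sigma)c(\sigma')
=-\sum_{\tau\in\Delta_{n+1}}w_\tau\,(\delta c)(\tau)^2.\qedhere\]
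\end{proof}

We use the Hodge index theorem in the following form, valid in every characteristic \cite[Exp.~XIII, \S7]{SGA6}.
Let $Z$ be smooth, projective and connected of dimension $m\geqslant2$, let $L$ be ample, and let $D\in N^1(Z)$ satisfy $D\cdot L^{m-1}=0$.
Then $D^2\cdot L^{m-2}\leqslant0$, with equality only if $D=0$.

\begin{theorem}\label{thm: harmonic}
A cocycle is pluriharmonic if and only if it is orthogonal to all coboundaries for \eqref{eq: inner}.
In particular the map $\ch^n\to H^n(\Delta,\Q)$ is bijective for every $n$.
\end{theorem}

\begin{proof}
We may assume that $1\leqslant n\leqslant d$.
By \eqref{eq: adjoint}, a cocycle $c$ is orthogonal to the coboundaries if and only if every $D_\rho(c)$ has degree zero with respect to $L$.
This holds if $c$ is pluriharmonic.

Conversely, assume that these degrees vanish.
If $n=d$, each $Y_\rho$ is a connected curve, so $D_\rho(c)=0$.
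If $n<d$, the Hodge index theorem shows that each summand on the left in Proposition~\ref{prop: bochner} is at most zero.
The sum is zero because $\delta c=0$.
Thus every summand vanishes, and the equality case gives $D_\rho(c)=0$.

The last statement follows because \eqref{eq: inner} is positive definite.
\end{proof}

\subsection{The product structure}\label{subsec: product}

To multiply pluriharmonic forms, we extend the operator $D_\rho$ to simplices of all dimensions.
For $\sigma\succ\rho$, let $v(\sigma)$ be the vertex of $\sigma$ which is not in $\rho$.

\begin{definition}
Let $\alpha$ be a piecewise constant $n$-form, $\rho$ any simplex, and $o\in V(\rho)$.
We define an element of $N^1(Y_\rho)\otimes\bigwedge^{n-1}T_\rho^\vee$ by
\[\Theta_\rho(\alpha):=\sum_{i\in V(\rho)}[\cl_i]\otimes\iota(e_i-e_o)\alpha_\rho
+\sum_{\sigma\succ\rho}[Y_\sigma]\otimes\big(\iota(e_{v(\sigma)}-e_o)\alpha_\sigma\big)\big|_{T_\rho}.\]
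\end{definition}

Replacing $o$ by $o'$ changes this by the tensor product of the left hand side of \eqref{eq: triple} for $\rho$ with $\iota(e_o-e_{o'})\alpha_\rho$.
Hence $\Theta_\rho(\alpha)$ does not depend on $o$.
Contraction is a graded derivation, so
\begin{equation}\label{eq: leibniz}
\Theta_\rho(\alpha\wedge\beta)=\Theta_\rho(\alpha)\wedge\beta_\rho+(-1)^n\alpha_\rho\wedge\Theta_\rho(\beta).
\end{equation}

\begin{lemma}\label{lem: theta}
A piecewise constant form $\alpha$ is pluriharmonic if and only if $\Theta_\rho(\alpha)=0$ for all simplices $\rho$.
\end{lemma}

\begin{proof}
Let $n$ be the degree of $\alpha$.
The case $n=0$ is trivial, so assume that $n\geqslant1$.
If $\dim\rho<n-1$, then $\Theta_\rho(\alpha)=0$ for degree reasons.

If $\rho=(i_0<\cdots<i_{n-1})$, then $\alpha_\rho=0$.
Take $o=i_0$ and evaluate $\Theta_\rho(\alpha)$ on the basis $e_{i_1}-e_{i_0},\ldots,e_{i_{n-1}}-e_{i_0}$ of $T_\rho$.
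The result is $-D_\rho(c_\alpha)$.
Thus $\alpha$ is pluriharmonic exactly when $\Theta_\rho(\alpha)=0$ for all $\rho\in\Delta_{n-1}$.

Finally let $\dim\rho\geqslant n$, and let $\rho'$ be a face of $\rho$ of dimension $n-1$.
We claim that
\begin{equation}\label{eq: compatible}
\Theta_{\rho'}(\alpha)\big|_{Y_\rho}=\Theta_\rho(\alpha)\big|_{T_{\rho'}}
\qquad\text{in }N^1(Y_\rho)\otimes\textstyle\bigwedge^{n-1}T_{\rho'}^\vee.
\end{equation}
Choose $o\in V(\rho')$.
On both sides the terms indexed by $i\in V(\rho')$ vanish, since $\alpha_{\rho'}=0$.
Let $\sigma'\succ\rho'$ have additional vertex $v$.
The restriction of $[Y_{\sigma'}]\in N^1(Y_{\rho'})$ to $Y_\rho$ is as follows.
\begin{itemize}
\item If $v\in V(\rho)$ and $\sigma'$ is not a face of $\rho$, then $Y_{\sigma'}$ is disjoint from $Y_\rho$, and the restriction is zero.
\item If $v\in V(\rho)$ and $\sigma'$ is a face of $\rho$, the restriction is $[\cl_v]$, by \eqref{eq: bundles} and the previous case.
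\item If $v\notin V(\rho)$, the restriction is the sum of the $[Y_\sigma]$ over those $\sigma\succ\rho$ which have $\sigma'$ as a face.
\end{itemize}
Each $v\in V(\rho)\setminus V(\rho')$ and each $\sigma\succ\rho$ occurs exactly once in this list.
The forms attached to them on the two sides agree, because $\alpha$ is compatible with restriction to faces.
This proves \eqref{eq: compatible}.

An element of $\bigwedge^{n-1}T_\rho^\vee$ is determined by its restrictions to the faces of dimension $n-1$.
Hence \eqref{eq: compatible} shows that $\Theta_\rho(\alpha)=0$ if $\alpha$ is pluriharmonic.
\end{proof}

\begin{proposition}\label{prop: algebra}
The wedge product of two pluriharmonic forms is pluriharmonic.
\end{proposition}

\begin{proof}
The product is piecewise constant, so Lemma~\ref{lem: theta} and \eqref{eq: leibniz} apply.
\end{proof}

\section{The homotopy type of the skeleton}\label{sec: homotopy}

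Let $A_{\mathrm{PL}}(\Delta)$ be the commutative dg-algebra of compatible families of polynomial differential forms with rational coefficients on the simplices of $\Delta$.
Integration identifies its cohomology with the algebra $H^*(\Delta,\Q)$ \cite{Sullivan}.
The space $\Delta$ is \emph{formal} if $A_{\mathrm{PL}}(\Delta)$ is quasi-isomorphic to a commutative dg-algebra with zero differential.

\begin{theorem}\label{thm: formal}
The dual complex of every $Y$ as in \S\ref{subsec: prelim} is formal over $\Q$.
In particular, if $X$ has projective strictly semistable reduction, then $|X_C|$ is formal over $\Q$.
\end{theorem}

\begin{proof}
By Proposition~\ref{prop: algebra}, $\ch^*$ is a subalgebra of $A_{\mathrm{PL}}(\Delta)$, and the differential vanishes on it.
The inclusion is a quasi-isomorphism by Theorem~\ref{thm: harmonic}.
By Berkovich \cite{Berkovich1999}, the space $|X_C|$ deformation retracts onto the dual complex of the geometric special fibre.
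\end{proof}

The next corollary is the analogue of Kotschick's bound for Riemannian manifolds on which products of harmonic forms are harmonic \cite{Kotschick}.

\begin{corollary}\label{cor: torus bound}
Let $X$ be either a rigid space with projective strictly semistable reduction, or any geometrically connected smooth proper variety over $K$.
Assume that $A=H^*(|X_C|,\Q)$ satisfies Poincar\'e duality in dimension $m$.
Then $A$ embeds as a graded algebra into $\bigwedge^*\Q^m$.
In particular $\dim A^n\leqslant\binom mn$ for all $n$.
\end{corollary}

\begin{proof}
We first embed $A$ into an algebra $\ch^*$.
In the first case this is Theorem~\ref{thm: harmonic} and Proposition~\ref{prop: algebra}.
In the second case, after a finite extension of $K$, there is an alteration $X'\to X$ such that $X'$ has a projective strictly semistable model \cite[Thm.~6.5]{deJong}.
The map $A\otimes\Q_\ell\to H^*_{\text{\'et}}(X_C,\Q_\ell)$ is injective \cite[Thm.~1.1]{Berkovich2000}.
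So is the pull-back to $X'$ in \'etale cohomology, because $X$ is smooth and proper.
Hence $A\to H^*(|X'_C|,\Q)$ is injective, and the target is an algebra $\ch^*$.

By Lemma~\ref{lem: constant}, a generator of $A^m$ is non-zero on some $m$-simplex $\sigma$.
Consider the algebra homomorphism $A\to\bigwedge^*T_\sigma^\vee$, $\alpha\mapsto\alpha_\sigma$.
By duality, every non-zero graded ideal of $A$ contains $A^m$.
So this homomorphism is injective.
\end{proof}

\begin{remark}
\begin{enumerate}
\item The bound is attained by a product of $m$ Tate curves.
The wedge product on $\bigwedge^2\R^4$ has signature $(3,3)$.
Hence a closed oriented four-manifold with $b_2^+>3$ or $b_2^->3$ is not homotopy equivalent to any such $|X_C|$, whatever the dimension of $X$.
\item Theorem~\ref{thm: formal} does not extend to all smooth proper rigid spaces.
Let $\Gamma$ be the group of automorphisms of $(\mathbb{G}_m^{\mathrm{an}})^3$ generated by $y\mapsto\pi y$, $z\mapsto\pi z$ and $(x,y,z)\mapsto(\pi x,y,yz)$.
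It acts freely, properly and cocompactly on the skeleton $\R^3$.
The quotient $(\mathbb{G}_m^{\mathrm{an}})^3/\Gamma$ is smooth and proper.
It has the homotopy type of the Heisenberg nilmanifold, which is not formal.
\end{enumerate}
\end{remark}

\section{Monodromy and Frobenius}\label{sec: weights}

For the rest of the article $X$ has projective strictly semistable reduction, with model $\cx$ and special fibre $Y$.
We apply Section~\ref{sec: pluriharmonic} to $Y_{\overline k}$ and put $\beta_n:=\dim H^n(\Delta,\Q)=b_n(|X_C|)$.

\subsection{Review of the weight spectral sequence}

Let $H^n$ denote either $H^n_{\text{\'et}}(X_C,\Q_\ell)$ or the Hyodo--Kato cohomology $H^n_\hk(Y)$.
Accordingly, let $\Lambda$ be $\Q_\ell$ or $F$, and use geometric $\ell$-adic or rational crystalline cohomology for the strata.
Put $Y^{(m)}=\coprod_{\sigma\in\Delta_m}Y_\sigma$.
There is a Frobenius-equivariant spectral sequence
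\begin{equation}\label{eq: wss}
E_1^{-r,n+r}=\bigoplus_{j\geqslant\max(0,-r)}H^{n-r-2j}(Y^{(r+2j)})(-r-j)\ \Longrightarrow\ H^n.
\end{equation}
See \cite{RapoportZink,Nakayama} for the $\ell$-adic case and \cite{Mokrane,Nakkajima2005} for the $p$-adic case.
It depends only on the log special fibre, and has the following properties.
\begin{itemize}
\item On each summand, $d_1$ is, up to signs, the sum of the alternating restriction map and the alternating Gysin map.
\item It degenerates at $E_2$, so that $\gr^W_{n+r}H^n=E_2^{-r,n+r}$.
\item The power $N^r\colon E_2^{-r,n+r}\to E_2^{r,n-r}$ of the monodromy operator is induced, up to a non-zero scalar, by the identity on $E_1$.
\item In the $\ell$-adic case, cup product with $c_1(L)$ acts on $E_1$ by cup product on the strata.
\end{itemize}

\subsection{The outer weights}

\begin{theorem}\label{thm: outer}
For every $n\geqslant0$ the map
\[N^n\colon\gr^W_{2n}H^n\longrightarrow\gr^W_0H^n\]
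is an isomorphism between spaces of dimension $\beta_n$.
In $\ell$-adic cohomology, for $n\leqslant d$ and $w\in\{0,2n\}$, every ample line bundle $L$ on $Y$ induces an isomorphism
\[c_1(L)^{d-n}\colon\gr^W_wH^n\longrightarrow\gr^W_{w+2d-2n}H^{2d-n}.\]
\end{theorem}

\begin{proof}
The row $E_1^{\bullet,0}$ is $C^\bullet\otimes\Lambda$.
Hence $\gr^W_0H^n=H^n(\Delta,\Lambda)$.

At the other end, $E_1^{-n-1,2n}=0$ and $E_1^{-n,2n}=C^n\otimes\Lambda$.
Up to signs, the outgoing differential is
\begin{equation}\label{eq: edge}
C^n\otimes\Lambda\longrightarrow H^2(Y^{(n-1)})\oplus H^0(Y^{(n+1)}),\qquad c\longmapsto\big((D_\rho(c))_\rho,\ \delta c\big),
\end{equation}
where the first summand is absent for $n=0$.
Numerical and homological equivalence agree for divisors, and $N^1(Y_\rho)\otimes\Lambda$ injects into $H^2(Y_\rho)$, as one sees by pairing with curves.
Therefore $\gr^W_{2n}H^n=\ch^n\otimes\Lambda$.
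Up to a scalar, $N^n$ sends a cocycle to its class.
The first statement now follows from Theorem~\ref{thm: harmonic}.

For dimension reasons,
\[E_1^{n,2d-2n}=E_1^{-n,2d}=H^{2d-2n}(Y^{(n)})=(C^n\otimes\Lambda)^\vee,\qquad E_1^{n+1,2d-2n}=0.\]
By Poincar\'e duality on the strata, the differential into $E_1^{n,2d-2n}$ is the transpose of \eqref{eq: edge} up to signs.
Likewise, the row $E_1^{\bullet,2d}$ is the chain complex of $\Delta$.
Thus
\[\gr^W_{2d-2n}H^{2d-n}=(\ch^n\otimes\Lambda)^\vee,\qquad\gr^W_{2d}H^{2d-n}=H^n(\Delta,\Lambda)^\vee.\]
For both values of $w$, the map $c_1(L)^{d-n}$ is induced by the inner product \eqref{eq: inner}.
By Theorem~\ref{thm: harmonic}, this inner product gives a perfect pairing between $\ch^n$ and $H^n(\Delta,\Q)$.
\end{proof}

\subsection{Symmetry of the outer slopes}

For an isocrystal $M$, let $m_\lambda(M)$ be the multiplicity of the slope $\lambda$.
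Let $Z$ be smooth and projective over $k=\mathbb{F}_q$.
The Frobenius eigenvalues on its crystalline cohomology $H^a(Z)$ are stable under $x\mapsto q^a/x$ \cite{KatzMessing}.
Hence
\begin{equation}\label{eq: slope symmetry}
m_\lambda(H^a(Z))=m_{a-\lambda}(H^a(Z)).
\end{equation}
The part of slopes less than one is $H^a(Z,W\co)[1/p]$ \cite[II.3]{Illusie}, and it vanishes if $H^a(Z,\co)=0$.
In that case all slopes of $H^a(Z)$ lie in $[1,a-1]$.

\begin{definition}
Let $n\geqslant1$.
We say that $Y$ satisfies $(V_n)$ if
\begin{itemize}
\item $H^{n-\dim\sigma}(Y_\sigma,\co)=0$ for all $\sigma$ with $0<\dim\sigma<n$, and
\item $H^n(Y_\sigma,\co)=0$ for all $\sigma\in\Delta_1$.
\end{itemize}
\end{definition}

This puts no condition on the irreducible components.
Condition $(V_2)$ says that $H^1(\co)$ and $H^2(\co)$ vanish on the double loci.

\begin{proposition}\label{prop: slopes}
Assume $(V_n)$.
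For $0\leqslant\lambda<1$ we have
\[m_\lambda(H^n_\hk(Y))=m_{n-\lambda}(H^n_\hk(Y))=m_\lambda(H^n(Y^{(0)}))+
\begin{cases}\beta_n&\text{if }\lambda=0,\\0&\text{otherwise.}\end{cases}\]
\end{proposition}

\begin{proof}
Consider a summand $H^{n-m}(Y^{(m)})(-r-j)$ of total degree $n$ in \eqref{eq: wss}, where $m=r+2j$.
Note that $j\geqslant0$ and $r+j\geqslant0$.
If $0<m<n$, its slopes lie in $[1+r+j,\,n-1-j]\subset[1,n-1]$ by $(V_n)$.
If $m=n$, it has the single slope $n-j$, where $0\leqslant j\leqslant n$.
So slopes outside $[1,n-1]$ can occur only in $H^n(Y^{(0)})$, in $E_1^{n,0}$ and in $E_1^{-n,2n}$.

By Theorem~\ref{thm: outer}, the last two contribute to $E_2$ the slopes $0$ and $n$, each with multiplicity $\beta_n$.

The differential maps $H^n(Y^{(0)})$ into $H^n(Y^{(1)})$, whose slopes lie in $[1,n-1]$ by $(V_n)$.
The incoming differential has source
\[E_1^{-1,n}=\bigoplus_{j\geqslant0}H^{n-2-2j}(Y^{(1+2j)})(-1-j),\]
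whose slopes also lie in $[1,n-1]$.
Thus the part of $H^n(Y^{(0)})$ with slopes outside this interval survives unchanged.
We conclude by \eqref{eq: slope symmetry}.
\end{proof}

\section{Comparison of Hodge numbers}\label{sec: hodge}

In this section we pass from Frobenius slopes to the Hodge numbers of the generic fibre.

\begin{theorem}\label{thm: hodge}
Let $X$ have projective strictly semistable reduction, and let $n\geqslant1$.
\begin{enumerate}
\item We have $h^{n,0}\geqslant\beta_n$ and $h^{0,n}\geqslant\beta_n$.
\item If $Y$ satisfies $(V_2)$, then $h^{2,0}=h^{0,2}$.
\item If $Y$ satisfies $(V_n)$ and the Newton and Hodge polygons of $H^n_\hk(Y)$ agree, then $h^{n,0}=h^{0,n}$.
\item If $H^a(Y_\sigma,\co)=0$ and $H^0(Y_\sigma,\Omega^a)=0$ for all $\sigma$ and all $a>0$, then $h^{n,0}=h^{0,n}=\beta_n$.
\end{enumerate}
\end{theorem}

Smooth projective rational varieties satisfy the vanishing conditions in (iv), since these groups are birational invariants \cite{ChatzistamatiouRuelling}.
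Condition $(V_n)$ is empty for good reduction.
So Petrov's examples \cite{Petrov} show that (ii) has no direct analogue in higher degrees.

\begin{corollary}
A rigid threefold with projective strictly semistable reduction whose double surfaces have $H^1(\co)=H^2(\co)=0$ satisfies $h^{i,j}=h^{j,i}$ for all $i,j$.
\end{corollary}

\begin{proof}
Degree one is \cite{HansenLi}, and degree two is Theorem~\ref{thm: hodge}~(ii).
The remaining degrees follow by Serre duality.
\end{proof}

We prove the first three parts of the theorem in \S\ref{subsec: admissible} and the last one in \S\ref{subsec: residues}.

\subsection{Weak admissibility}\label{subsec: admissible}

The Hodge--de Rham spectral sequence of $X$ degenerates \cite{Scholze}.
Put $D=H^n_\hk(Y)$, and give $D\otimes_FK\cong H^n_\dr(X)$ the Hodge filtration.
By the semistable comparison theorem for proper formal schemes \cite{ColmezNiziol2017}, $D$ is weakly admissible.
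Write $t_H$ for the sum of the Hodge jumps and $t_N$ for the sum of the slopes.
Weak admissibility means that $t_H(D)=t_N(D)$, and that $t_H\leqslant t_N$ on every $(\varphi,N)$-submodule.
Consequently $t_H\geqslant t_N$ on every quotient.

\begin{proof}[Proof of Theorem~\ref{thm: hodge}~(i)--(iii)]
By Theorem~\ref{thm: outer}, the quotient $\gr^W_{2n}D$ has dimension $\beta_n$.
It has the single slope $n$, and its Hodge jumps are at most $n$.
So they all equal $n$, and $\mathrm{Fil}^n=H^0(X,\Omega^n)$ surjects onto $\gr^W_{2n}D\otimes_FK$.
Similarly, the submodule $W_0D$ has dimension $\beta_n$ and slope $0$.
So $W_0D\otimes_FK$ meets $\mathrm{Fil}^1$ trivially and injects into $H^n(X,\co)$.
This proves (i).

Under $(V_2)$, Proposition~\ref{prop: slopes} shows that the slopes of $D=H^2_\hk(Y)$ are symmetric about $1$.
Hence
\[h^{1,1}+2h^{2,0}=t_H(D)=t_N(D)=\dim D=h^{2,0}+h^{1,1}+h^{0,2},\]
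which is (ii).

In the situation of (iii) we have $h^{0,n}=m_0(D)$ and $h^{n,0}=m_n(D)$.
These agree by Proposition~\ref{prop: slopes}.
\end{proof}

\subsection{Residues and overconvergent Hyodo--Kato cohomology}\label{subsec: residues}

\begin{lemma}\label{lem: h0n}
If $H^a(Y_\sigma,\co)=0$ for all $\sigma$ and all $a>0$, then $h^{0,n}=\beta_n$.
\end{lemma}

\begin{proof}
A constant Zariski sheaf $M$ on $Y$ has a Mayer--Vietoris resolution by the constant sheaves on the $Y^{(m)}$.
These are flasque, so $\mathrm{R}\Gamma(Y_{\mathrm{Zar}},M)$ is the cochain complex of $\Delta$ with coefficients in $M$.
The inclusion of the constants into $\co_\cx$ gives a morphism
\[\mathrm{R}\Gamma(Y_{\mathrm{Zar}},\co_K)\longrightarrow\mathrm{R}\Gamma(\cx,\co_\cx)\]
of perfect complexes over $\co_K$.
Its derived reduction modulo $\pi$ is the map $\mathrm{R}\Gamma(Y_{\mathrm{Zar}},k)\to\mathrm{R}\Gamma(Y,\co_Y)$.
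Comparing the Mayer--Vietoris resolutions of $k$ and $\co_Y$, the hypothesis shows that this is a quasi-isomorphism.
We conclude by Nakayama's lemma and inverting $\pi$.
\end{proof}

To bound $h^{n,0}$ we restrict classes to subspaces of $X$ which are not proper.
We use the following theorem of Colmez and Nizio\l{} \cite{ColmezNiziol2025}, which builds on the overconvergent theory of Gro\ss{}e-Kl\"onne \cite{GrosseKloenne}.
For smooth dagger varieties $Z$ over $C$ there are functorial complexes $\mathrm{R}\Gamma_\hk(Z)$ over $F^{\mathrm{nr}}$ with Frobenius, and functorial quasi-isomorphisms
\[\mathrm{R}\Gamma_\hk(Z)\widehat{\otimes}_{F^{\mathrm{nr}}}C\cong\mathrm{R}\Gamma_\dr(Z).\]
If $Z$ comes from a semistable model, then $H^n_\hk(Z)$ is the Hyodo--Kato cohomology of the special fibre, with scalars extended to $F^{\mathrm{nr}}$.
In particular $H^n_\hk(X_C)$ has the same slopes as $H^n_\hk(Y)$.
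For the overconvergent torus $\{|t_1|=\cdots=|t_n|=1\}$, the group $H^n_\hk$ has dimension one and slope $n$.

\begin{proposition}\label{prop: residues}
If $H^0(Y_\sigma,\Omega^a)=0$ for all $\sigma$ and all $a>0$, then $h^{n,0}\leqslant m_n(H^n_\hk(Y))$.
\end{proposition}

\begin{proof}
After an unramified extension, choose for each $\sigma\in\Delta_n$ a rational point $y_\sigma\in Y_\sigma$ which lies on no smaller stratum.
Fix an isomorphism
\[\widehat{\co}_{\cx,y_\sigma}\cong\co_K[[t_0,\ldots,t_n,s_1,\ldots,s_{d-n}]]/(t_0\cdots t_n-\pi).\]
Setting $s=0$ gives a morphism to $X$ from the open polyannulus
\[P_\sigma=\{|t_1|,\ldots,|t_n|<1,\ |t_1\cdots t_n|>|\pi|\}.\]
A form $\eta\in H^0(X,\Omega^n)$ pulls back to $f_\sigma\dlog t_1\wedge\cdots\wedge\dlog t_n$.
Let $R_\sigma(\eta)\in K$ be the constant term of the Laurent series $f_\sigma$.

We claim that $R=(R_\sigma)_\sigma\colon H^0(X,\Omega^n)\to K^{\Delta_n}$ is injective.
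Let $\omega^n$ be the locally free sheaf of relative logarithmic $n$-forms on $\cx$.
Scale a non-zero $\eta$ so that it lies in $H^0(\cx,\omega^n)$ and is not divisible by $\pi$.
Since $Y$ is reduced, $\eta$ is non-zero on some component $Y_i$.
The restriction $\omega^n|_{Y_i}$ is the sheaf of $n$-forms with logarithmic poles along the other components.
Through residues, the graded pieces of its weight filtration are
\[\bigoplus_{\sigma\in\Delta_m,\ i\in V(\sigma)}\Omega^{n-m}_{Y_\sigma},\qquad 0\leqslant m\leqslant n.\]
By hypothesis, those with $m<n$ have no global sections.
So $\eta|_{Y_i}$ has a non-zero constant residue along some $Y_\sigma$ with $\sigma\in\Delta_n$.
For this $\sigma$, represent $f_\sigma$ by a power series $\sum_ua_ut^u\in\co_K[[t_0,\ldots,t_n]]$.
Up to sign, the residue is the reduction of $a_0$.
Substituting $t_0=\pi/(t_1\cdots t_n)$, we find that
\[R_\sigma(\eta)=\sum_{m\geqslant0}a_{(m,\ldots,m)}\pi^m\]
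is a unit.
This proves the claim.

Choose $r\in|C^\times|$ with $|\pi|^{1/n}<r<1$, and let $S_\sigma\subset P_{\sigma,C}$ be the locus $|t_1|=\cdots=|t_n|=r$ with its overconvergent structure.
It is isomorphic to the overconvergent torus, and the constant term identifies $H^n_\dr(S_\sigma)$ with $C$.
Global forms on $X$ are closed.
Hence the injective map $R\otimes_KC$ factors through the restriction map
\[H^n_\dr(X_C)\longrightarrow\bigoplus_{\sigma\in\Delta_n}H^n_\dr(S_\sigma),\]
which therefore has rank at least $h^{n,0}$.
By functoriality, this restriction is the scalar extension of a Frobenius-equivariant map $H^n_\hk(X_C)\to\bigoplus_\sigma H^n_\hk(S_\sigma)$.
Its target has the single slope $n$, so its rank is at most $m_n(H^n_\hk(Y))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm: hodge}~(iv)]
Lemma~\ref{lem: h0n} gives $h^{0,n}=\beta_n$.
The hypothesis implies $(V_n)$ and $m_0(H^n(Y^{(0)}))=0$.
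So $m_n(H^n_\hk(Y))=\beta_n$ by Proposition~\ref{prop: slopes}, and Proposition~\ref{prop: residues} gives $h^{n,0}\leqslant\beta_n$.
The opposite inequality is part (i).
\end{proof}

\end{document}
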